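\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[No a priori $L^p$ estimate for the Boltzmann equation]
{The cutoff Boltzmann equation has no a priori $L^p$ estimate for any $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of large solutions to the inhomogeneous Boltzmann equation rests on mass, energy and entropy. We prove that no Lebesgue norm can be added to this list. For Maxwellian molecules and hard potentials $0\le\gamma<1$ with angular cutoff, and for every $p>1$, there are smooth solutions whose $L^p$ norm grows by an arbitrarily large factor. On the torus, for $1<p<3$, this happens in an arbitrarily short time and arbitrarily close in $L^p$ to equilibrium. For a generic datum in $L^p$ with finite energy, no DiPerna--Lions solution is bounded in $L^p$ near the initial time. The proof builds a refrigerator out of the gas itself. A fast dilute beam, shaped after a Besicovitch-type set, removes the energetic particles of a long thin cloud and spares the others.
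\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

He and Zhou \cite{HZ} obtained estimates for the Boltzmann equation that are uniform in the angular cutoff, and used them to remove the cutoff for small perturbations of a Maxwellian. For large data the obstacle comes earlier. Even with a fixed cutoff, the only known a priori control of the size of a solution is the $L\log L$ bound of the $H$-theorem. Two facts suggest that more could be true.
\begin{enumerate}
\item Free transport preserves every $L^p$ norm.
\item For hard potentials, the spatially homogeneous equation propagates $L^p$ bounds uniformly in time \cite{Gu,MV}.
\end{enumerate}
We show that the combination of transport and collisions propagates no $L^p$ norm, however close $p>1$ is to $1$.

\subsection{The cutoff Boltzmann equation}
We consider
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,
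\end{equation}
where $v\in\R^3$, and $x\in\R^3$ or $x\in\T^3=(\R/2\pi\mathbb Z)^3$. The collision operator is $Q(g,h)=Q^+(g,h)-h\,\nu[g]$, with
\[
Q^+(g,h)=\int_{\R^3\times\mathbb S^2}B\,g(v_*')h(v')\,dv_*d\sigma,\qquad
\nu[g]=\int_{\R^3\times\mathbb S^2}B\,g(v_*)\,dv_*d\sigma,
\]
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Write $\cos\theta=\sigma\cdot(v-v_*)/|v-v_*|$. Our standing assumption is the following.
\begin{itemize}
\item[(A)] $B=|v-v_*|^\gamma b(\cos\theta)$ with $0\le\gamma<1$. The function $b\ge0$ is bounded, is supported in $0\le\theta\le\pi/2$, and does not vanish almost everywhere.
\end{itemize}
The support condition is the usual symmetrization. Assumption (A) covers the kernels $B^\epsilon$ of \cite{HZ} for $0\le\gamma<1$ and every small $\epsilon>0$. In particular it covers the Maxwellian and all hard inverse power laws with Grad's cutoff. After multiplying $F$ by a constant we may assume $\int b\,d\sigma=1$, so that $\nu[g]=|\cdot|^\gamma*g$.

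\subsection{Problems and difficulties}
We address two questions.

\smallskip
{\bf Problem 1:} Is there a $p>1$ such that $\|F(t)\|_{L^p}$ is controlled by $\|F_0\|_{L^p}$ for all smooth solutions of \eqref{BE}?

{\bf Problem 2:} If $F_0\in L^p$ has finite mass and energy, does at least one of the renormalized solutions of DiPerna and Lions \cite{DL} stay bounded in $L^p$ for a short time?
\smallskip

The known bounds beyond entropy need smallness, symmetry, a short time in a subcritical class, or a hypothesis on the solution. For the last kind see Imbert--Silvestre \cite{IS} without cutoff and He--Jiang--Kim--Lee--Park \cite{HJKLP} with cutoff.

There are also negative results. Chen and Holmer \cite{CH} proved ill-posedness in low regularity Sobolev spaces through norm \emph{deflation}, caused by the loss term; see also \cite{CSZ}. Nonuniqueness for hard spheres, from a rough datum, is the subject of \cite{OAI}. Finite time singularities have been constructed for $\sqrt3<\gamma\le2$ in \cite{BCGJVY} for the Landau equation and in \cite{JSWZZ} for the cutoff Boltzmann equation. These are modelled on isentropic Euler implosions, along which the $L^p$ norms of the local Maxwellian are constant. To our knowledge, none of these works answers Problem 1 or Problem 2.

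The difficulty is greatest for $p$ near $1$, where $\frac1{p-1}\int(F^p-F)$ approximates the decreasing quantity $\int F\log F$. It does not suffice to make $F$ large somewhere. If a cloud multiplies its phase space density by $A$, it must keep much more than the fraction $A^{1-p}$ of its mass. Moreover, any device used to cool the cloud is part of $F_0$, so it must weigh less than the cloud in a norm that is almost the mass.

\subsection{Notations}
We set $\jv=(1+|v|^2)^{1/2}$, $m_\alpha(v)=e^{-\alpha|v|^2}$, $x=(x_\perp,x_3)$ and $v=(v_\perp,v_3)$. Primes and stars denote evaluation at $v',v_*,v_*'$. Lebesgue norms are taken in all the variables $x,v$ on which a function depends. We use
\[
\cQ(g,h)=Q^+(g,h)+Q^+(h,g),\qquad \cA_\alpha g=\cQ(m_\alpha,g)+m_\alpha\nu[g],
\]
\[
\cI[g](t,x,v)=\int_0^tg(s,x-(t-s)v,v)\,ds .
\]
A function is \emph{Gaussian-bounded} on $[0,T]$ if its modulus is at most $Km_\alpha$ there, for some $K,\alpha>0$. Unless stated otherwise, a \emph{solution} is a nonnegative Gaussian-bounded function that satisfies the equation along characteristics.

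A \emph{weak solution} on $\T^3$ is a nonnegative $F\in C([0,T];L^1)$ with two properties. Along almost every characteristic, the gain and loss terms are integrable and \eqref{BE} holds. For all $t$, one has $\|\jv^2F(t)\|_{L^1}\le\|\jv^2F_0\|_{L^1}$. The solutions constructed by DiPerna and Lions belong to this class.

\subsection{Main results}
The first theorem answers Problem 1.

\begin{thm}\label{main1}
Assume (A). Let $p_0>1$ and $A>0$. There are $T>0$ and a nonzero, nonnegative $F_0\in C_c^\infty(\R^3\times\R^3)$ such that \eqref{BE} has a smooth solution on $[0,T]$ with
\[
\|F(T)\|_{L^p}\ge A\,\|F_0\|_{L^p}\qquad\text{for all }p\in[p_0,\infty].
\]
\end{thm}

\begin{rmk}
If $F$ is a solution, so is $c^{-3-\gamma}F(t,x/c,v/c)$, and so is $\Lambda F(\Lambda t,\Lambda x,v)$. For a given $p$ we can therefore normalize $\|F_0\|_{L^p}=1$. Thus no estimate $\|F(t)\|_{L^p}\le C(\|F_0\|_{L^p})$ holds, whatever the function $C$.
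\end{rmk}

The second theorem shows that for $p<3$ it does not help to let the constant depend on time, mass, energy and entropy.

\begin{thm}\label{main2}
Assume (A). Let $1<p<3$ and $\eta>0$, and let $F_{\rm in}\ge0$ be Gaussian-bounded on $\T^3\times\R^3$. There are a time $\tau\in(0,\eta)$ and a smooth $g_0\ge0$, supported in $|v|\le1$, such that the solution of \eqref{BE} with datum $F_{\rm in}+g_0$ exists on $[0,\tau]$ and
\[
\|g_0\|_{L^p}\le\eta,\qquad \|F(\tau)\|_{L^p}\ge\eta^{-1}.
\]
\end{thm}

\begin{rmk}
One may take for $F_{\rm in}$ the global Maxwellian $\mu$. The mass, energy and relative entropy of the perturbation are then as small as we wish. For $p=2$ we obtain norm inflation in $L^2_{x,v}$ for the usual unknown $\mu^{-1/2}(F-\mu)$.
\end{rmk}

The third theorem answers Problem 2. Let $X_p$ be the set of $F_0\ge0$ on $\T^3\times\R^3$ with $\|F_0\|_{L^p}+\|\jv^2F_0\|_{L^1}<\infty$. It is complete for this norm. Its elements have finite entropy, so each of them generates a global weak solution.

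\begin{thm}\label{main3}
Assume (A) and let $1<p<3$. For all $F_0$ in a dense $G_\delta$ subset of $X_p$, every weak solution with datum $F_0$ satisfies
\[
\sup_{0\le t\le\tau}\|F(t)\|_{L^p}=\infty\qquad\text{for every }\tau>0 .
\]
\end{thm}

\begin{rmk}
Several questions are not settled here. The proof does not cover hard spheres, soft potentials or the equation without cutoff. For the latter it only shows, when $0\le\gamma<1$, that a general $L^p$ estimate cannot be inherited from the cutoff approximations. We do not exclude estimates in Orlicz classes between $L\log L$ and the spaces $L^p$, or estimates that lose part of the exponent. We make no claim of blow-up from smooth data.
\end{rmk}

\subsection{Ideas and novelties}
The construction has three parts.

\subsubsection{Evaporative cooling}
Suppose that we repeatedly delete from a homogeneous gas the particles with $2\le v_1\le3$, and let the rest relax. The deleted particles are energetic, so few of them can be lost, and the temperature tends to zero. This is the evaporative cooling of atomic physics \cite{Hess}.

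\subsubsection{A selector of velocities}
An absorption rate $k(t,x)$ seems to treat all velocities alike. But a very strong absorber deletes exactly those particles whose world line meets its support. The Venetian blind construction of Besicovitch and Davies, see \cite{Dav,Fal}, gives a set in the $(t,x_1)$-plane that meets every line with slope in $[2,3]$ and very few others.

\subsubsection{An absorber made of gas}
A beam of speed $U\gg1$ and density $U^{-\gamma}$ knocks out slow particles at a rate of order one. The use of the loss term of one part of a solution to destroy another part appears in \cite{CH}. Here we must also show that the beam is cheap and that the collision products do no harm.

The mass of the beam is of order $U^{1-\gamma}$, which is large. However, a cloud is transparent to the beam up to a length of the same order. We take a cloud of length slightly less than $U^{1-\gamma}$ along the beam and of fixed width. The two masses then differ by a small power of $U$, while the phase space density of the beam is $O(U^{-1})$. This is what reaches every $p>1$. Since the cloud is thin and $\gamma<1$, almost all collision products leave it sideways without colliding again.

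\subsection{Plan of the article}
Section 2 contains the comparison estimates. Section 3 treats the equation with a prescribed absorber. In Section 4 we replace the absorber by a beam and prove Theorem \ref{main1}. Theorems \ref{main2} and \ref{main3} are proved in Section 5. The appendix contains two classical lemmas.

\section{Comparison estimates}

In this section $k=k(t,x)\ge0$ is bounded, and we consider
\begin{equation}\label{BEk}
\partial_tF+v\cdot\nabla_xF+kF=Q(F,F),\qquad F|_{t=0}=F_0\ge0 .
\end{equation}
We recall the local theory of Kaniel and Shinbrot \cite{KS}. If $F_0\le Km_\alpha$, there is a unique solution on an interval $[0,\tau]$, and
\begin{equation}\label{local}
0\le F\le2Km_{\alpha/2},\qquad \tau=\tau(K,\alpha)>0 .
\end{equation}
The time does not depend on $k$. Indeed, $Ke^{ct}m_{\alpha-ct}$ is a supersolution for the gain term alone when $c$ is large and $t$ is small.

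\subsection{Elementary bounds}
Conservation of energy gives
\begin{equation}\label{gauss}
Q^+(m_\alpha g,m_\alpha h)=m_\alpha\int B\,(m_\alpha)_*\,g_*'h'\,dv_*d\sigma .
\end{equation}
The change of variable $v_*\to v_*'$ of \cite{ADVW} produces the factor $\cos^{-3-\gamma}(\theta/2)\le4$. Hence for $g\ge0$,
\begin{equation}\label{change}
\int B\,g_*'\,dv_*d\sigma\le4\,\nu[g].
\end{equation}
If $\sigma$ is uniformly distributed on $\mathbb S^2$, the first components of $v'$ and $v_*'$ are uniformly distributed on an interval $J$ of length $|v-v_*|$. As $b$ is bounded, for $\psi\ge0$ we have
\begin{equation}\label{arch}
\int b\,\big(\psi(v_1')+\psi(v_{*1}')\big)d\sigma\le\frac C{|v-v_*|}\int_J\psi .
\end{equation}

Given $\alpha,T,\lambda>0$, define on $[0,T]$ the weight
\begin{equation}\label{defM}
M(t,v)=\exp\Big(\lambda t-\alpha\big(1-\tfrac t{2T}\big)|v|^2\Big).
\end{equation}
Then $m_\alpha\le M\le e^{\lambda T}m_{\alpha/2}$. By \eqref{gauss},
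\begin{equation}\label{AM}
\cA_\alpha M+e^{-\lambda T}Q^+(M,M)\le C_\alpha\jv M,
\end{equation}
where $C_\alpha$ does not depend on $\lambda$.

Call $\phi(x)>0$ \emph{admissible} if it is bounded and Lipschitz with $|\nabla\phi|\le2\phi$. Given $N>0$, choose $\lambda$ so large that $\lambda+\frac\alpha{2T}|v|^2-2|v|\ge N\jv$ for all $v$. Integration along characteristics then yields, for every admissible $\phi$,
\begin{equation}\label{super}
\phi(x-tv)m_\alpha+N\,\cI[\jv\phi M]\le\phi M .
\end{equation}

\begin{lem}\label{linear}
Let $\mathcal T$ be a positive linear operator acting in $v$, possibly depending on $(t,x)$. Assume that $\mathcal Tm_\beta\le c_\beta\jv m_\beta$ for $0<\beta\le\alpha$, with $c_\beta$ locally bounded in $\beta$. Let $\phi$ be admissible and $c\ge0$. If $z\ge0$ is Gaussian-bounded on $[0,T']$, $T'\le T$, and
\[
z\le c\,\phi(x-tv)m_\alpha+\cI[\mathcal Tz],
\]
then $z\le Cc\,\phi\,m_{\alpha/2}$. The constant $C$ depends only on $T$, $\alpha$ and the $c_\beta$.
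\end{lem}
\begin{proof}
Let first $c=0$. After decreasing $\alpha$, we have $z\le\Theta M$ for some finite $\Theta$. For $\lambda$ large, \eqref{super} gives $z\le\Theta\,\cI[\mathcal TM]\le\frac12\Theta M$. Iterating, we get $z=0$. In general, \eqref{super} shows that $(z-c\phi M)_+$ satisfies the hypothesis with $c=0$, for $\lambda$ large.
\end{proof}

We record three consequences for a solution $F$ of \eqref{BEk}.

{\it Continuation.} Suppose that $\int e^{\beta_0|v|^2}F\,dv$ is bounded for all $x$ and $t<T$, with $\beta_0>0$. By \eqref{gauss} and \eqref{change}, $Q^+(F,m_\beta)\le4m_\beta\nu[F/m_\beta]$. So Lemma \ref{linear} applies to $z=F$ and $\mathcal T=Q^+(F,\cdot)$, for small $\alpha<\beta_0$. It gives a Gaussian bound that is uniform for $t<T$. By \eqref{local}, the solution extends past $T$.

{\it Localization.} If $F\le Km_\alpha$ on $[0,T]$ and $F_0\le K\phi m_\alpha$, the same choice of $\mathcal T$ gives
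\begin{equation}\label{loc}
F\le C(K,\alpha,T)\,\phi\,m_{\alpha/2}.
\end{equation}

{\it Smoothness.} The fields $\nabla_x$ and $t\nabla_x+\nabla_v$ commute with transport and act on $Q$ by the Leibniz rule. Lemma \ref{linear}, applied inductively to difference quotients, shows that a solution of \eqref{BE} with $F_0\in C_c^\infty$ is smooth.

\subsection{A comparison principle}
Let $\bar F\ge0$ be Gaussian-bounded on $[0,T]$ and absolutely continuous along characteristics. Its residual is
\[
\cR=\partial_t\bar F+v\cdot\nabla_x\bar F+k\bar F-Q(\bar F,\bar F).
\]
For $\Phi\ge0$ put $\mathcal N(\Phi)=\cQ(\bar F,\Phi)+Q^+(\Phi,\Phi)+\bar F\nu[\Phi]$. This expression is increasing in $\Phi$.

\begin{lem}\label{compare}
Let $F_0\ge0$ be Gaussian-bounded. Suppose that $\Phi\ge0$ satisfies $\sup_{t,x}\int e^{\beta|v|^2}\Phi\,dv<\infty$ for some $\beta>0$, and that on $[0,T]$
\begin{equation}\label{barrier}
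|F_0-\bar F(0)|(x-tv,v)+\cI\big[\mathcal N(\Phi)+|\cR|\big]\le\Phi .
\end{equation}
Then the solution of \eqref{BEk} exists on $[0,T]$, and $|F-\bar F|\le\Phi$.
\end{lem}
\begin{proof}
On a compact interval of existence,
\[
(\partial_t+v\cdot\nabla_x+k+\nu[F])(F-\bar F)=Q^+(F,F)-Q^+(\bar F,\bar F)-\bar F\nu[F-\bar F]-\cR .
\]
Since $k+\nu[F]\ge0$, the function $r=|F-\bar F|$ satisfies the reverse of \eqref{barrier}. Let $z=(r-\Phi)_+$. As $0\le r-z\le\Phi$, and as $\bar F$ and $r$ are Gaussian-bounded,
\[
z\le\cI[\mathcal N(r)-\mathcal N(r-z)]\le K\,\cI[\cA_\alpha z]
\]
for some $K,\alpha>0$. Lemma \ref{linear} gives $z=0$. Thus $F\le\bar F+\Phi$, and the continuation criterion applies.
\end{proof}

The next lemma allows errors of large amplitude, provided that they occupy few velocities.

\begin{lem}\label{stable}
Given $K,\alpha,T>0$, there are $\varepsilon_0,C>0$ with the following property. Let $k=0$ and $0\le\bar F,\Psi\le Km_\alpha$ on $[0,T']$, $T'\le T$, with $\Psi$ constant along characteristics. Assume that $F_0\ge0$ and that, for some $\varepsilon\le\varepsilon_0$,
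\[
|F_0-\bar F(0)|\le\Psi(0)+\varepsilon m_\alpha,\qquad |\cR|+\cA_\alpha\Psi\le\varepsilon\jv m_\alpha .
\]
Then $F$ exists on $[0,T']$, and $|F-\bar F|\le\Psi+C\varepsilon m_{\alpha/4}$.
\end{lem}
\begin{proof}
Take $\Phi=\Psi+C_1\varepsilon M$, where $M$ is built on $\alpha/2$. We have $\mathcal N(\Psi)\le2K\cA_\alpha\Psi$. Hence, for a suitable $C_1(K,\alpha,T)$,
\[
|F_0-\bar F(0)|(x-tv,v)+\cI[\mathcal N(\Psi)+|\cR|]\le\Psi+C_1\varepsilon m_{\alpha/2}.
\]
If $C_1\varepsilon e^{\lambda T}\le1$, then \eqref{AM} gives
\[
\mathcal N(\Phi)-\mathcal N(\Psi)\le C_1\varepsilon(2K+1)C_{\alpha/2}\jv M .
\]
Choose $\lambda$ so that \eqref{super} holds with $N=(2K+1)C_{\alpha/2}$, and then choose $\varepsilon_0$. Now \eqref{barrier} holds.
\end{proof}

\section{Cooling by a prescribed absorber}

Fix $h_0\in C_c^\infty(\{|v|<1\})$ with $h_0\ge0$ and $\int h_0=1$. Fix a smooth function $0\le\zeta\le1$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $L\ge R\ge1$ set
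\[
a(x)=\zeta(|x_\perp|/R)\,\zeta(|x_3|/L).
\]
This section is devoted to the following result.

\begin{prop}\label{cool}
Let $r>0$. There are $T,R,K,\alpha>0$, a ball $\cB\subset\R^3$ of radius $r$, and a nonnegative $k=k(t,x_\perp)\in C_c^\infty((0,T)\times\R^2)$ with the following property. For every $L\ge R$, the solution $W$ of \eqref{BEk} with datum $a(x)h_0(v)$ exists on $[0,T]$, satisfies $W\le Km_\alpha$, and
\[
\int_{\cB}W(T,x,v)\,dv\ge\frac12\qquad\text{whenever }a(x)=1 .
\]
\end{prop}

\subsection{The homogeneous problem}
Let $I=[2,3]$. Consider times $0<t_1<\dots<t_n<T$ and a number $a\in[0,1]$. Let $h^a(t,v)$ solve $\partial_th=Q(h,h)$ between the times $t_j$, with
\[
h^a(0)=ah_0,\qquad h^a(t_j+)=h^a(t_j-)\,1_{v_1\notin I}.
\]
By Lemma \ref{homog}, each $h^a$ exists and is Gaussian-bounded on $[0,T]$.

\begin{lem}\label{evap}
Let $r>0$. The times can be chosen so that $\int_{\cB}h^1(T)\,dv\ge\frac23$ for some ball $\cB$ of radius $r$. Moreover, there are $C,\alpha>0$ such that
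\begin{equation}\label{lip}
|h^a-h^{a'}|\le C|a-a'|\,m_\alpha\qquad\text{on }[0,T],\text{ for all }a,a'\in[0,1].
\end{equation}
\end{lem}
\begin{proof}
We have $\int h_0|v|^2\le1$, and each deleted particle has $|v|^2\ge4$. So, whatever the times, $h^1$ has mass in $[\frac34,1]$ and energy at most $1$.

We choose the times inductively. Let $\mu_j$ be the Maxwellian with the mass, momentum and energy of $h^1$ after $j$ deletions. By Lemma \ref{homog}, we can choose $t_{j+1}$ so that the next deletion removes a mass of at least $\frac12\int_{v_1\in I}\mu_j$. These masses are summable. The mean velocities and temperatures of the $\mu_j$ are bounded, and their masses are at least $\frac34$. Therefore the temperatures tend to zero. We stop at a large $n$ and put $T=t_n+1$. Chebyshev's inequality gives the ball $\cB$.

Fix $a'\in[0,1]$ and apply Lemma \ref{stable}, with $\bar F=h^{a'}$ and $\Psi=0$, on the $n+1$ intervals in turn. Deletions do not increase $|h^a-h^{a'}|$. We obtain a common Gaussian bound for all $h^a$ with $a$ near $a'$. By compactness there is a common bound for all $a\in[0,1]$. Repeating the argument with these uniform constants gives \eqref{lip}.
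\end{proof}

\subsection{The selector of velocities}

\begin{lem}\label{blind}
For $0<\eta<\frac14$ there is a smooth function $k_\eta(t,y)\ge0$ on $\R^2$, periodic in $y$ and supported in $0<t<\eta$, with the following properties.
\begin{enumerate}
\item $\int k_\eta(t,y+tw)\,dt\ge\eta^{-1}$ for all $y\in\R$ and $w\in I$.
\item Let $t\ge\eta$ and $y\in\R$. Consider the slopes $w\in[-\eta^{-1},\eta^{-1}]\setminus I$ for which the line of slope $w$ through $(t,y)$ meets $\supp k_\eta$. They form a set of measure at most $5\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\pi_w(t,y)=y-wt$ and
\[
\Sigma=[-\eta^{-1},2-\eta]\cup[3+\eta,\eta^{-1}].
\]
In this proof constants may depend on $\eta$.

{\it Step 1: The Venetian blind.} Let $e(\varphi)=(\cos\varphi,\sin\varphi)$, where
\[
\arctan(3+\eta)\le\varphi\le\pi+\arctan(2-\eta).
\]
These directions include all slopes in $\Sigma$ and stay away from those in $I$. So there are $c_0,C_0>0$ such that, for $w\in I$, we have $|\pi_we(\varphi)|\ge c_0$ and $\log|\pi_we(\varphi)|$ is $C_0$-Lipschitz in $\varphi$. Divide the range of $\varphi$ into $N$ equal parts by points $\varphi_0<\dots<\varphi_N$, and set
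\[
e_i=c_0^{-1}e^{C_0(\varphi_i-\varphi_0)}e(\varphi_i).
\]
These vectors are bounded independently of $N$, and
\begin{equation}\label{mono}
1\le|\pi_we_0|\le|\pi_we_1|\le\dots\le|\pi_we_N|\qquad(w\in I).
\end{equation}

We define sets $S_i$, each a union of $N^{2i}$ segments with vector $N^{-2i}e_i$. The set $S_0$ is one segment with vector $e_0$. To obtain $S_{i+1}$, cut each segment of $S_i$ into $N^2$ equal pieces. Replace each piece by the segment with the same midpoint and with vector $N^{-2i-2}e_{i+1}$.

By \eqref{mono}, $\pi_wS_{i+1}\supset\pi_wS_i$ for $w\in I$. Thus $\pi_wS_N$ contains an interval of length $1$ for every $w\in I$.

Now let $w\in\Sigma$. For some $i$ we have $|\pi_wS_i|\le|\pi_we_i|\le C/N$. For every $j$, the set $S_{j+1}$ lies within distance $CN^{-2j-2}$ of the $N^{2j}$ segments of $S_j$. Hence $|\pi_wS_{j+1}|\le|\pi_wS_j|+CN^{-2}$. Summing over $j\ge i$ gives $|\pi_wS_N|\le C/N$.

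Fix $N$ large and then $\varrho>0$ small, so that the $2\varrho$-neighborhood $S'$ of $S_N$ satisfies
\[
|\pi_wS'|\le\eta^2\qquad(w\in\Sigma).
\]
After a translation, $S'\subset\{t>0\}$.

{\it Step 2: Periodization.} Choose a smooth $\chi\ge0$ supported in the $\varrho$-neighborhood of $S_N$. Take it so large on the $\varrho/2$-neighborhood that $\int\chi\,dt\ge\eta^{-1}$ along every line that meets $S_N$ and has slope in $I$. For small $\ell>0$ put
\[
k_\eta(t,y)=\ell^{-1}\sum_{j\in\mathbb Z}\chi(t/\ell,\,y/\ell-j).
\]
The support condition and (1) hold.

The line in (2) meets $\supp k_\eta$ exactly when
\[
(y-tw)/\ell\in\pi_w(\supp\chi)+\mathbb Z .
\]
Cut $\Sigma$ into intervals of length $\ell/t\le\ell/\eta$, leaving at most two shorter ones. If $\ell$ is small, then $\pi_w(\supp\chi)\subset\pi_{w_0}S'$ for any two points $w,w_0$ of the same interval. As $w$ runs through a full interval, $(y-tw)/\ell$ runs through one period. So the slopes in question fill a fraction at most $\eta^2$ of it. Adding the short intervals and the two gaps between $\Sigma$ and $I$, we find a measure of at most $2\eta+2\ell/\eta+2\eta\le5\eta$.
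\end{proof}

\subsection{Proof of Proposition \ref{cool}}
Take the times and the ball from Lemma \ref{evap}, and put $t_{n+1}=T$. For small $\eta$ define
\[
R=\eta^{-1},\qquad k(t,x_\perp)=\zeta\Big(\frac{|x_\perp|}{3R}\Big)\sum_{j=1}^nk_\eta(t-t_j,x_1),\qquad h(t,x,v)=h^{a(x)}(t,v).
\]
Let $E_j$ be the set of $(t,x,v)$ with the following two properties. First, $v_1\in[-\eta^{-1},\eta^{-1}]\setminus I$. Second, the line of slope $v_1$ through $(t,x_1)$ meets the support of $k_\eta(\cdot-t_i,\cdot)$ for some $i\le j$. The set $E_j$ is invariant under free transport, and $E_0$ is empty. By Lemma \ref{blind}(2),
\begin{equation}\label{thin}
|\{v_1:(t,x,v)\in E_j\}|\le5n\eta\qquad\text{for all $x$ and all }t\ge t_j+\eta .
\end{equation}

We claim that $W$ exists up to time $t_{j+1}$, and that
\begin{equation}\label{ind}
|W-h|\le C(\eta+1_{E_j})\,m_\alpha\qquad\text{on }[t_j+\eta,t_{j+1}].
\end{equation}
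For $j=0$ the interval is $[0,t_1]$. At the right endpoint, $h$ is taken before the deletion. The constants $C,\alpha>0$ may change finitely many times, but they never depend on $\eta$ or $L$. We argue by induction.

{\it Step 1: Between two deletions.} Suppose that \eqref{ind} holds at the left endpoint; this is trivial for $j=0$. On the interval we have $k=0$. We use Lemma \ref{stable} with $\bar F=h$ and $\Psi=C1_{E_j}m_\alpha$. Since $|\nabla a|\le C\eta$, the bound \eqref{lip} gives $|\cR|\le C\eta\jv m_\alpha$. By \eqref{gauss}, \eqref{arch} and \eqref{thin},
\[
\cQ(m_\alpha,\Psi)\le C\eta\,m_\alpha\int|v-v_*|^{\gamma-1}(m_\alpha)_*\,dv_*\le C\eta\,m_\alpha .
\]
Also $\nu[\Psi]\le C\eta\jv$ by \eqref{thin}. So for small $\eta$ the lemma gives \eqref{ind} on the whole interval.

{\it Step 2: During a deletion.} Let $j\ge1$ and suppose that \eqref{ind} holds for $j-1$. By \eqref{local}, $W\le Cm_\alpha$ on $[t_j,t_j+\eta]$. Hence $|Q(W,W)|\le C\jv m_\alpha$ there. Let $\omega(x,v)$ be the integral of $k$ over this time interval, along the characteristic that ends at $(x,v)$. Then
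\[
|W(t_j+\eta,x,v)-e^{-\omega}W(t_j,x-\eta v,v)|\le C\eta\jv m_\alpha .
\]
In the same way, $|h(t_j+\eta)-1_{v_1\notin I}h(t_j-)|\le C\eta\jv m_\alpha$. With \eqref{lip} and the induction hypothesis we get, at time $t_j+\eta$,
\[
|W-h|\le C(\eta\jv+1_{E_{j-1}})m_\alpha+|e^{-\omega}-1_{v_1\notin I}|\,h(t_j-,x,v).
\]
The last term vanishes if $a(x)=0$, and is at most $C\eta\jv m_\alpha$ if $|v|>\eta^{-1}$. In the remaining case the characteristic stays in $|x_\perp|\le3R$. If $v_1\in I$, Lemma \ref{blind}(1) gives $e^{-\omega}\le\eta$. If $v_1\notin I$, then $\omega=0$ outside $E_j$. After decreasing $\alpha$, this is \eqref{ind} at time $t_j+\eta$.

The induction is complete, and it also gives $W\le Km_\alpha$ on $[0,T]$. By \eqref{ind} and \eqref{thin}, $\int|W-h|(T,x,v)\,dv\le C\eta$ for all $x$. It remains to fix $\eta$ so small that $C\eta\le\frac16$. \qed

\section{Replacing the absorber by a beam}

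In this section $r,T,R,k$ and $\cB$ are those of Proposition \ref{cool}. Constants may depend on them, but not on the large parameter $U$. Fix $\varsigma>0$ with $3\varsigma<1-\gamma$, and put
\begin{equation}\label{param}
\delta=U^{-\varsigma},\qquad V=\delta^{-1},\qquad L=\delta^2U^{1-\gamma},\qquad \kappa=\gamma+3\varsigma<1 .
\end{equation}
Note that $L\to\infty$ as $U\to\infty$. Let $W$ be the solution of Proposition \ref{cool} for this $L$. Define
\[
\phi(x)=\exp\big(-\operatorname{dist}(x,\{0\}\times[-2L,2L])\big).
\]
Both $\phi$ and $\phi^2$ are admissible. By \eqref{loc}, after changing $K$ and $\alpha$,
\begin{equation}\label{Wloc}
0\le W\le K\phi^2m_\alpha .
\end{equation}
The time that a particle spends near the cloud is controlled by
\begin{equation}\label{transit}
\cI[\phi]\le C\langle v_1\rangle^{-1},\qquad \cI[\phi]\le CL/|v_3| .
\end{equation}

\subsection{The beam}
Fix a smooth $\chi\ge0$ supported in $\{|\xi_\perp|<1,\ 1<\xi_3<2\}$, with $\int\xi_3^\gamma\chi(\xi)\,d\xi=1$. Set
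\[
g(v)=U^{-1-\gamma}V^{-2}\chi\Big(\frac{v_\perp}V,\frac{v_3}U\Big),\qquad
G(t,x,v)=k\Big(t-\frac{x_3}{v_3},\,x_\perp-\frac{x_3}{v_3}v_\perp\Big)g(v).
\]
Then $G$ solves the free transport equation, and $G(0)\in C_c^\infty$. We have $\int g\le CU^{-\gamma}$ and $\int v_3^\gamma g=1$. A change of variables gives $\|G(0)\|_{L^1}=\|k\|_{L^1_{t,x_\perp}}\int v_3g$. Therefore
\begin{equation}\label{Gnorm}
\|G(0)\|_{L^1}\le CU^{1-\gamma},\qquad\|G(0)\|_{L^\infty}\le CU^{-1}.
\end{equation}

\begin{lem}\label{beamlem}
For $0\le t\le T$ the following bounds hold.
\begin{enumerate}
\item $G\le C1_{|x_\perp|\le CV}\,g$ and $\nu[G]\le C\jv$.
\item $\phi\,|\nu[G]-k|\le C\delta\jv$.
\item $\cI[\nu[G]]\le C\delta$ for $v\in\supp g$.
\end{enumerate}
\end{lem}
\begin{proof}
On the support of $G$ we have $|x_3/v_3|\le T$ and $|v_\perp|\le V$. This gives the first bound in (1). The second follows from $\int g\le CU^{-\gamma}$.

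For $v_*\in\supp g$ we have $\big||v-v_*|^\gamma-v_{*3}^\gamma\big|\le(|v|+V)U^{\gamma-1}$. Since $k$ is Lipschitz and $\int v_3^\gamma g=1$,
\[
|\nu[G]-k|\le C(|v|+V+V|x_3|)/U .
\]
Now (2) follows from $\phi|x_3|\le CL$ and $VL/U\le\delta$.

For fixed $t,x,v_{*3}$, the function $G(t,x,v_*)$ vanishes unless $v_{*\perp}$ lies in a disc of radius $CU/|x_3|$. So for $v\in\supp g$,
\[
\nu[G]\le C\min\{1,\,U^2V^{-2}x_3^{-2}\}.
\]
Along the characteristic, $dt\le dx_3/U$. The time integral is thus at most $C/V=C\delta$.
\end{proof}

\subsection{Interaction of the beam and the cloud}

\begin{prop}\label{beam}
For large $U$, the solution $F$ of \eqref{BE} with datum $W(0)+G(0)$ exists on $[0,T]$, and
\[
\sup_{t,x}\int(W-F)_+\,dv\le C\delta .
\]
\end{prop}
\begin{proof}
We apply Lemma \ref{compare} to the equation without absorption, with $\bar F=W+G$. The residual is
\[
\cR=(\nu[G]-k)W+G\nu[\bar F]-\big(Q^+(\bar F,\bar F)-Q^+(W,W)\big).
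\]
We look for a barrier of the form
\[
\Phi=\delta\phi M+C_1\delta G+D(t,v),
\]
with $M$ as in \eqref{defM}. The three terms account for the error in the cloud, the depletion of the beam, and the collision products. Write $\bar F+\Phi=S+H$, where
\[
S=W+\delta\phi M,\qquad H=(1+C_1\delta)G+D .
\]
Then $\mathcal N(\Phi)+|\cR|\le J_1+J_2+J_3$, with
\begin{align*}
J_1&=\cQ(S,H)+Q^+(H,H),\\
J_2&=G\,\nu[S+H],\\
J_3&=Q^+(S,S)-Q^+(W,W)+W\big(|\nu[G]-k|+\nu[\Phi]\big).
\end{align*}
The constants $C_1$ and $\lambda$ will be fixed independently of $U$. So for large $U$ we may assume $C_1\delta\le1$ and $\delta e^{\lambda T}\le1$. This gives
\begin{equation}\label{SH}
S\le(K+1)\phi\,m_{\alpha/2},\qquad H\le2G+D .
\end{equation}
Steps 1 and 2 use $S$ and $H$ only through \eqref{SH}. Their constants therefore do not depend on $C_1$ or $\lambda$.

{\it Step 1: Construction of $D$ with $\cI[J_1]\le D$.} Put
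\[
P_t(v)=\exp\Big(-\big(2-\tfrac tT\big)\frac{|v|^2}{U^2}\Big),\qquad D=e^{\Lambda t}P_t\,d(v),\qquad m=m_{\alpha/4},
\]
where $\Lambda\ge1$ and $d\ge0$ are to be found. Let $\psi=1_{|x_\perp|\le CV}$ be the indicator in Lemma \ref{beamlem}(1). For large $U$ we have $S\le C\phi P_tm$ and $G\le C\psi P_tg$. Moreover,
\begin{equation}\label{kernel}
|v-v_*|^\gamma P_t(v_*)\le CU^\gamma(1+|v|/U).
\end{equation}
Let $\cQ_0$ denote the operator $\cQ$ with $\gamma=0$. From \eqref{gauss} and \eqref{kernel},
\begin{align*}
J_1\le CP_t\Big\{&\phi\,\cQ(m,g)+\psi\,\cQ(g,g)+e^{\Lambda t}\phi\,\cQ(m,d)\\
&+e^{\Lambda t}U^\gamma\Big(1+\frac{|v|}U\Big)\cQ_0(g+e^{\Lambda T}d,\,d)\Big\}.
\end{align*}

We integrate along characteristics. The factor $P_t$ increases with $t$. By \eqref{transit} and the definition of $\psi$,
\[
\cI[\phi]+V^{-1}\cI[\psi]\le C\langle v_1\rangle^{-\kappa},
\]
\[
\cI[e^{\Lambda t}\phi]\le Ce^{\Lambda t}\min\{\Lambda^{-1},\langle v_1\rangle^{-1}\}\le Ce^{\Lambda t}\Lambda^{\kappa-1}\langle v_1\rangle^{-\kappa}.
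\]
For the last term we use
\[
\Big(1+\frac{|v|}U\Big)\int_0^te^{\Lambda s}P_s\,ds\le\frac{1+|v|/U}{\Lambda+|v|^2/(TU^2)}\,e^{\Lambda t}P_t\le C\Lambda^{-1/2}e^{\Lambda t}P_t .
\]
So it suffices to solve $d=\mathcal K(d)$, where, for a suitable $C$ independent of $\Lambda$,
\begin{align*}
\mathcal K(d)={}&C\langle v_1\rangle^{-\kappa}\big(\cQ(m,g)+V\cQ(g,g)+\Lambda^{\kappa-1}\cQ(m,d)\big)\\
&+C\Lambda^{-1/2}U^\gamma\cQ_0(g+e^{\Lambda T}d,\,d).
\end{align*}

Since $\kappa<1$, the mean of $\langle\cdot\rangle^{-\kappa}$ over any interval of length $l$ is at most $C\langle l\rangle^{-\kappa}$. The pre-post collisional change of variables and \eqref{arch} give, for $f_1,f_2\ge0$,
\begin{equation}\label{escape}
\int\langle v_1\rangle^{-\kappa}\cQ(f_1,f_2)\,dv\le C\iint\langle v-v_*\rangle^{\gamma-\kappa}f_1(v)f_2(v_*)\,dv\,dv_* .
\end{equation}
Recall that $0<\kappa-\gamma<1$. For the pair $(m,d)$ the right-hand side is at most $C\|d\|_{L^1}$. For $(m,g)$ it is at most $CU^{-\kappa}$. For $(g,g)$ we use $\langle v-v_*\rangle\ge|v_3-v_{*3}|$ and find at most $CU^{-\gamma-\kappa}$. As $VU^{-\kappa}=\delta^2U^{-\gamma}$, we obtain
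\[
\|\mathcal K(d)\|_{L^1}\le C_0\delta^2U^{-\gamma}+C_0(\Lambda^{\kappa-1}+\Lambda^{-1/2})\|d\|_{L^1}+C_0e^{\Lambda T}U^\gamma\|d\|_{L^1}^2 .
\]
Fix $\Lambda$ so that the linear coefficient is at most $\frac14$. For large $U$, the map $\mathcal K$ then preserves the set of $d\ge0$ with $\|d\|_{L^1}\le2C_0\delta^2U^{-\gamma}$. The iterates of $0$ increase. By monotone convergence their limit $d$ is a fixed point in this set. Using \eqref{kernel} once more, we get
\begin{equation}\label{Dsmall}
\int e^{|v|^2/U^2}D\,dv\le C\delta^2,\qquad\nu[D]\le C\delta^2(1+|v|/U).
\end{equation}

{\it Step 2: Estimate of $J_2$.} Since $G$ is constant along characteristics, $\cI[J_2]=G\,\cI[\nu[S+H]]$. Let $v\in\supp g$. Then $\nu[S]\le CU^\gamma\phi$, so \eqref{transit} and \eqref{param} give
\[
\cI[\nu[S]]\le CU^{\gamma-1}L=C\delta^2 .
\]
By Lemma \ref{beamlem}(3) and \eqref{Dsmall}, $\cI[\nu[H]]\le C\delta$. We can therefore fix $C_1$ so that $\cI[J_2]\le C_1\delta G$.

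{\it Step 3: Estimate of $J_3$.} By \eqref{Wloc}, Lemma \ref{beamlem} and \eqref{Dsmall},
\[
W\big(|\nu[G]-k|+\nu[C_1\delta G+D]\big)\le C_2\delta\jv\phi\,m_\alpha,
\]
where $C_2$ does not depend on $\lambda$. By \eqref{AM}, the remaining part of $J_3$ is at most
\[
\delta\phi\big(K\cA_\alpha M+\delta Q^+(M,M)\big)\le(K+1)C_\alpha\delta\jv\phi M .
\]
Fix $\lambda$ so that \eqref{super} holds with $N=C_2+(K+1)C_\alpha$. Then $\cI[J_3]\le\delta\phi M$.

The three steps prove \eqref{barrier}. The barrier has a Gaussian moment by \eqref{Dsmall}. So $F$ exists on $[0,T]$, and
\[
F\ge\bar F-\Phi\ge W-\delta\phi M-D .
\]
Integration in $v$ ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Choose $\varsigma$ so that also $1+2\varsigma<p_0$. Let $r$ be so small that $|\cB|\le1$, and let $F$ be the solution of Proposition \ref{beam}. Put $\Omega=\{|x_\perp|\le R,\ |x_3|\le L\}$.

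For large $U$ we have $\int_{\cB}F(T,x,v)\,dv\ge\frac13$ for all $x\in\Omega$. By H\"older's inequality, for $p\ge p_0$,
\[
\|F(T)\|_{L^p}\ge\tfrac13\,|\cB|^{\frac1{p_0}-1}|\Omega|^{1/p}.
\]
On the other hand, $\|W(0)\|_{L^p}\le C_*|\Omega|^{1/p}$, where $C_*$ depends only on $h_0$. By \eqref{Gnorm}, interpolation and \eqref{param},
\[
\|G(0)\|_{L^p}\le CU^{\frac{2-\gamma}p-1}=CU^{\frac{1+2\varsigma}p-1}L^{1/p}\le|\Omega|^{1/p}
\]
for large $U$, uniformly in $p\ge p_0$. Hence
\[
\frac{\|F(T)\|_{L^p}}{\|F_0\|_{L^p}}\ge\frac{|\cB|^{\frac1{p_0}-1}}{3(C_*+1)} .
\]
This exceeds $A$ if $r$ was chosen small enough at the start. \qed

\section{Norm inflation and generic data on the torus}

\subsection{Proof of Theorem \ref{main2}}
Let $Z$ be a solution on $[0,T]\times\R^3\times\R^3$ given by Theorem \ref{main1}, with $p_0=p$ and $A=2\eta^{-2}$. Replacing $Z$ by $c^{-3-\gamma}Z(t,x/c,v/c)$, we may assume that $Z(0)$ is supported in $|v|\le1$. By \eqref{loc}, there are $K,\alpha>0$ with $Z\le Ke^{-|x|}m_\alpha$ and $F_{\rm in}\le Km_\alpha$.

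For a large integer $n$, define $P$ and $\Lambda$ by
\[
n^p(P/2\pi)^{p-3}\|Z(0)\|_{L^p}^p=\eta^p,\qquad\Lambda=nP/2\pi .
\]
Since $p<3$, both $P$ and $\Lambda$ tend to infinity with $n$. Put
\[
\bar F(t,x,v)=\sum_{j\in\mathbb Z^3}Z(t,x-Pj,v).
\]
Then $\bar F\le Cm_\alpha$. The residual consists of the collisions between different translates, so $|\cR|\le Ce^{-P/2}\jv m_\alpha$. Let $\tilde F$ be the solution with datum
\[
\bar F(0,x,v)+\Lambda^{-1}F_{\rm in}(x/\Lambda,v).
\]
By Lemma \ref{stable} with $\Psi=0$, it exists on $[0,T]$ for large $n$, and $\tilde F-\bar F\to0$ uniformly as $n\to\infty$.

The function $F(t,x,v)=\Lambda\tilde F(\Lambda t,\Lambda x,v)$ solves \eqref{BE} up to the time $\tau=T/\Lambda$, which is less than $\eta$ for large $n$. It is $2\pi$-periodic by uniqueness. Its datum is $F_{\rm in}+g_0$, where $g_0=\Lambda\bar F(0,\Lambda x,v)$. On $\T^3$ the function $g_0$ consists of $n^3$ disjoint rescaled copies of $Z(0)$. Therefore
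\[
\|g_0\|_{L^p}^p=n^3\Lambda^{p-3}\|Z(0)\|_{L^p}^p=\eta^p .
\]
Fix a ball $\mathcal O\subset\R^6$ with $\|Z(T)\|_{L^p(\mathcal O)}>\frac12\|Z(T)\|_{L^p}$. For large $n$ its translates by $(Pj,0)$ are disjoint. On each of them, $\tilde F(T)$ has $L^p$ norm at least $\frac12\|Z(T)\|_{L^p}$. The same change of variables then gives $\|F(\tau)\|_{L^p}\ge\frac12A\eta=\eta^{-1}$. \qed

\subsection{Proof of Theorem \ref{main3}}
For an integer $N\ge1$, let $\mathcal Z_N$ be the set of data in $X_p$ that have a weak solution on $[0,1/N]$ with $\sup_t\|F(t)\|_{L^p}\le N$. By Baire's theorem it suffices to show that $\mathcal Z_N$ is nowhere dense.

Gaussian-bounded data are dense in $X_p$. So by Theorem \ref{main2}, every nonempty open subset of $X_p$ contains a datum $\bar F_0$ whose Gaussian-bounded solution satisfies $\|\bar F(\tau)\|_{L^p}>N$ for some $\tau\le1/N$.

Suppose that $\bar F_0$ were a limit of data in $\mathcal Z_N$, with corresponding weak solutions $F^i$. Lemma \ref{weakstrong} gives $F^i(\tau)\to\bar F(\tau)$ in $L^1$. Fatou's lemma then gives $\|\bar F(\tau)\|_{L^p}\le N$, a contradiction. Thus the closure of $\mathcal Z_N$ has empty interior. \qed

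\section{Appendix}

The first lemma collects known facts on the homogeneous equation.

\begin{lem}\label{homog}
Let $h(0)\ge0$ be Gaussian-bounded, with positive mass. The solution of $\partial_th=Q(h,h)$ is global and is Gaussian-bounded on bounded time intervals. Along some sequence $t_i\to\infty$, it converges weakly in $L^1$ to the Maxwellian with the same mass, momentum and energy.
\end{lem}
\begin{proof}
We use the propagation of Gaussian moments. If $\int e^{\beta_0|v|^2}h(0)<\infty$ for some $\beta_0>0$, the energy-conserving solution satisfies $\sup_t\int e^{\beta|v|^2}h(t)<\infty$ for some $\beta>0$. See \cite{Bob} for $\gamma=0$, and \cite{ACGM} for $\gamma>0$ and integrable $b$. The continuation criterion of Section 2 gives the first assertion.

By the $H$-theorem, the entropy is bounded and its dissipation tends to zero along some sequence $t_i\to\infty$. A subsequence of $h(t_i)$ converges weakly in $L^1$ to a function $f$. By the moment bound, $f$ has the same mass, momentum and energy. The dissipation is a convex functional of $hh_*$, so it vanishes at $f$. That is, $f'f_*'=ff_*$ almost everywhere on $\{b>0\}$.

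On almost every collision sphere, the function $ff_*$ is therefore fixed by convolution with $b$. On spherical harmonics of degree $l\ge1$, this convolution has the multiplier $\int b\,P_l(\cos\theta)\,d\sigma<1$, where $P_l$ is the Legendre polynomial. So $ff_*$ is constant on almost every collision sphere, and $f$ is a Maxwellian.
\end{proof}

The second lemma is a form of the weak-strong principle of Lions \cite{Lions}.

\begin{lem}\label{weakstrong}
Let $F$ be a weak solution and $\bar F$ a Gaussian-bounded solution of \eqref{BE} on $[0,\tau]\times\T^3\times\R^3$. Then
\[
\|\jv^2(F-\bar F)(t)\|_{L^1}\le3e^{Ct}\|\jv^2(F-\bar F)(0)\|_{L^1},
\]
where $C$ depends only on $\bar F$.
\end{lem}
\begin{proof}
Call the left-hand side $y(t)$. We have $|F-\bar F|=F-\bar F+2(\bar F-F)_+$. The solution $\bar F$ conserves mass and energy, while their sum does not exceed its initial value for $F$. Hence
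\[
y(t)\le y(0)+2\|\jv^2(\bar F-F)_+(t)\|_{L^1}.
\]
Let $f=\min(F,\bar F)$. Both gain terms are at least $Q^+(f,f)$. Along almost every characteristic, therefore,
\begin{align*}
(\partial_t+v\cdot\nabla_x)(\bar F-F)_+
&\le Q^+(\bar F,\bar F)-Q^+(f,f)-1_{\bar F>F}\big(\bar F\nu[\bar F]-F\nu[F]\big)\\
&=Q(\bar F,\bar F)-Q(f,f)+1_{\bar F\le F}\bar F\nu[\bar F-f]+1_{\bar F>F}F\nu[F-f]\\
&\le Q(\bar F,\bar F)-Q(f,f)+\bar F\,\nu[|F-\bar F|].
\end{align*}
The functions $\bar F$ and $f$ are Gaussian-bounded, so the two collision terms integrate to zero against $\jv^2$. We obtain $y(t)\le3y(0)+C\int_0^ty$, and Gr\"onwall's inequality concludes the proof.
\end{proof}

\end{document}
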